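\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\lfo}{\lambda_{FO}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rk}{\operatorname{rk}}
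\newcommand{\detp}{\operatorname{det}_+}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\title[Flat Donaldson invariants]{Flat Donaldson invariants: homotopy invariance, and signs from surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the virtual fundamental class of the moduli space of flat connections on a closed 4-manifold is a homotopy invariant, up to one sign for each component. These signs all agree when the fundamental group is torsion-free and satisfies the Farrell--Jones conjecture.

For such groups, the Furuta--Ohta invariant and the Donaldson invariants of instanton number zero therefore depend only on the homotopy type. Mapping tori of lens spaces show that this fails in the presence of torsion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Furuta--Ohta invariant $\lfo$ is a four-dimensional counterpart of Casson's invariant. It was defined in \cite{FO} for smooth 4-manifolds with the homology of $S^1\times S^3$ whose infinite cyclic cover has the homology of $S^3$. Lin, Ruberman and Saveliev \cite{LRS1} extended it to the case where the cover only has the rational homology of $S^3$, and we call these manifolds \emph{admissible}. The invariant is one quarter of a signed count of irreducible flat $SU(2)$-connections. More generally, on a bundle of instanton number zero every anti-self-dual connection is flat, and Donaldson's construction becomes a way of counting representations of the fundamental group.

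The space being counted depends only on the homotopy type. The count, however, uses the smooth structure twice: the multiplicities come from perturbing the anti-self-duality equation, and the signs come from orienting its determinant line.

\vspace{.3cm}
\paragraph{\underline{Homotopy invariance}} We address the question of whether these counts are homotopy invariants. It matters for two reasons:
\begin{itemize}
\item $\lfo$ is conjectured to lift a Rohlin invariant, which in surgery theory records the action of $L_5(\zz[\zz])$ on manifolds of a fixed homotopy type \cite[Sec.~4.8]{RS1}. One would like to know whether $\lfo$ can detect the action of $L_5(\zz\pi)$.
\item The existing computations rely on a geometric structure, such as a fibration over the circle \cite{RS2,LRS2} or a torus surgery description \cite{Ma}. A homotopy equivalent manifold need not have this structure.
\end{itemize}

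To our knowledge, only special cases were known. Ruberman and Saveliev \cite{RS3} showed that their count for homology 4-tori is determined modulo 2 by the cup product. Zentner \cite{Zen} showed that the Casson-type invariants of Teleman \cite{Tel} vanish. Stable classification does not settle the question, since adding $S^2\times S^2$ destroys the counts.

Let $X$ be a closed oriented smooth 4-manifold, and $E$ a Hermitian bundle of rank $N\geq2$ whose adjoint bundle has $p_1=0$. Let $R(E)$ be its moduli space of projectively flat connections. A \emph{piece} of $R(E)$ is a compact open subset consisting of irreducible connections. A piece $Z$ may be very singular, but it carries a virtual class $[Z]^\vir$. An orientation preserving homotopy equivalence $f\colon X'\to X$ induces a homeomorphism $f^*\colon R(E)\to R(f^*E)$. It also determines a function $\sigma_f\colon R(E)\to\{\pm1\}$, which compares the two Donaldson orientations (Definition~\ref{def:sigma}).

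\begin{theo}\label{th:uptosign}
The function $\sigma_f$ is locally constant on every piece. If it takes the constant value $\varepsilon$ on a piece $Z$, then the homeomorphism $Z\to f^*Z$ carries $[Z]^\vir$ to $\varepsilon\,[f^*Z]^\vir$.
\end{theo}

No assumption on $\pi_1(X)$ is needed here. In particular the virtual class modulo 2 is always a homotopy invariant, and so is the integral class of a connected piece, up to sign.

\vspace{.3cm}
\paragraph{\underline{Signs from surgery}} It remains to compare the signs of different components. We express them as real spinor norms of a surgery obstruction, and deduce the following.

\begin{theo}\label{th:signs}
Assume that $\pi_1(X)$ is torsion-free and satisfies the Farrell--Jones conjecture in $K$- and $L$-theory. Then $\sigma_f$ is constant on $R(E)$. It equals $1$ if $E$ is trivial and $f$ preserves the homology orientations.
\end{theo}

The Farrell--Jones conjecture is known for hyperbolic groups, $CAT(0)$ groups, virtually solvable groups and 3-manifold groups \cite{BLR,BL,Weg,BFL}.

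\begin{cor}\label{cor:main}
Let $f\colon X'\to X$ be an orientation preserving homotopy equivalence, with $\pi_1(X)$ as in Theorem~\ref{th:signs}.
\begin{enumerate}
\item If $X$ is admissible and $f$ preserves the homology orientations, then $\lfo(X')=\lfo(X)$.
\item If $R(E)$ contains no reducible connection, then $f$ identifies the Donaldson invariants of $E$ and of $f^*E$, up to one overall sign.
\end{enumerate}
\end{cor}

The assumption on torsion cannot be removed.

\begin{prop}\label{prop:lens}
There are homotopy equivalent admissible manifolds $X_1$ and $X_2$, with fundamental group $\zz/7\rtimes\zz$, such that $|\lfo(X_1)|=3/4$ and $|\lfo(X_2)|=1/4$.
\end{prop}

The situation thus resembles that of $\rho$-invariants. These distinguish homotopy equivalent lens spaces, but are homotopy invariants for torsion-free groups satisfying an assembly conjecture \cite{Wei,Kes}.

\begin{remark}
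The manifolds of Proposition~\ref{prop:lens} do not lie in the smaller class originally considered in \cite{FO}. For a manifold in that class whose group is not covered by Theorem~\ref{th:signs}, we only prove invariance up to the signs $\sigma_f$.
\end{remark}

Theorem~\ref{th:uptosign} is proved in section~\ref{sec:uptosign}. It can be viewed as a nonlinear version of the homotopy invariance of twisted signatures \cite{Lus,HS}. The proof uses the fact that the curvature is an isotropic section, so that its zero set is unchanged when one divides by negative directions. We take this idea from the construction of virtual classes by Borisov and Joyce \cite{BJ}. In section~\ref{sec:signs} we compute the signs, prove Theorem~\ref{th:signs}, and give examples.

\section{Invariance up to signs}\label{sec:uptosign}

All 4-manifolds are closed, connected, oriented and smooth. All homotopy equivalences are smooth and orientation preserving.

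\subsection{Flat connections, orientations and virtual classes}

We begin by fixing notation for some standard constructions, see \cite{DK}.

\begin{defi}[Flat connections]
Let $\g_E$ be the bundle of traceless skew-adjoint endomorphisms of $E$. It has rank $n=N^2-1$, and we assume that $p_1(\g_E)=0$.
\begin{itemize}
\item $\A(E)$ is the affine space of connections of class $L^2_k$ on the $PU(N)$-bundle of $E$, for some $k\geq3$. The gauge group $\G(E)$ consists of the automorphisms of $E$ of determinant one. $\B^*(E)$ is the Hilbert manifold of gauge classes of connections with central stabilizer.
\item For $\g_E$-valued 2-forms, set $q(\beta,\gamma)=-\int_X\operatorname{tr}(\beta\wedge\gamma)$. Given a metric, $q(\beta,\beta)=\norm{\beta^+}^2_{L^2}-\norm{\beta^-}^2_{L^2}$. By Chern--Weil theory,
\begin{equation}\label{eq:isotropic}
q(F_A,F_A)=0\quad\text{for all }A\in\A(E).
\end{equation}
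Hence $F_A^+=0$ if and only if $F_A=0$.
\item $R(E)$ is the compact space of gauge classes of flat connections. For a flat connection $z$, we write $H^i_z$ for the cohomology of $d_z$ on $\g_E$-valued forms. The form $q$ is nondegenerate on $H^2_z$, and Hodge theory splits this space as $\Hh^+_z\oplus\Hh^-_z$.
\end{itemize}
\end{defi}

\begin{defi}[Orientations]
Write $\ori(H)$ for the orientation line of a vector space $H$. If $H$ has a nondegenerate symmetric form, its maximal positive subspaces form a contractible space. They therefore have a common orientation line $\ori^+(H)$, and orthogonal projection from one to another respects it. For a flat connection $z$, set
\[
o_z=\ori(H^0_z)\otimes\ori(H^1_z)\otimes\ori^+(H^2_z).
\]
This is the orientation line of the determinant of $D_z$, where $D_A=d_A^*\oplus d_A^+$.

The line bundle $\det D$ has two orientations over $\A(E)$, and by Donaldson \cite{Don} they are preserved by $\G(E)$. We fix one and call it $\oo_X$. When $E$ is trivial, we take the one given at the product connection by a homology orientation of $X$.
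\end{defi}

Let $f\colon X'\to X$ be a homotopy equivalence, and write $E'=f^*E$ and $z'=f^*z$. A homotopy $f_t$ of maps allows one to identify the bundles $f_t^*E$. The flat connections $f_t^*z$ then differ by a path of gauge transformations starting at the identity. Applying this to a homotopy inverse of $f$ shows that $f^*\colon R(E)\to R(E')$ is a homeomorphism, which takes pieces to pieces. Moreover $f^*\colon H^i_z\to H^i_{z'}$ is an isomorphism, and it preserves $q$ because $f$ has degree one.

\begin{defi}\label{def:sigma}
Let $f_\sharp\colon o_z\to o_{z'}$ be the isomorphism induced by $f^*$. We define $\sigma_f(z)=\pm1$ by $f_\sharp\oo_X=\sigma_f(z)\,\oo_{X'}$.
\end{defi}

Another choice of orientations, or a homotopy of $f$, changes $\sigma_f$ at most by an overall sign.

\begin{defi}[Charts and virtual classes]\label{def:chart}
The map $A\mapsto F_A^+$ is a Fredholm section of a Hilbert bundle $\E\to\B^*(E)$, of index $\delta=-n(1-b_1+b^+)$. Let $Z$ be a piece.
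\begin{itemize}
\item Choose a smooth subbundle $V\subset\E$ of finite rank, defined near $Z$, such that $V_z+\operatorname{im}d_z^+=\E_z$ for $z\in Z$. Near $Z$, the set $M=\{A\mid F_A^+\in V_A\}$ is a manifold of dimension $\delta+\rk V$. The section $s=F^+|_M$ of $V$ has zero set $Z$. We call $(M,V,s)$ a \emph{chart}, and we freely shrink $M$ around $Z$.
\item For $z\in Z$, the space $T_zM$ consists of the 1-forms $a$ with $d_z^+a\in V_z$, modulo exact forms. There is an exact sequence
\begin{equation}\label{eq:seq}
0\to H^1_z\to T_zM\xrightarrow{\ ds\ }V_z\to\Hh^+_z\to0,
\end{equation}
through which $\oo_X$ orients $\det TM\otimes\det V^*$.
\item The pull-back by $s$ of the Thom class of $V$ lies in the cohomology of $(M,M\setminus Z)$, with coefficients in $\ori(V)$. Its Alexander dual is the \emph{virtual class} $[Z]^\vir\in\check H_\delta(Z;\zz)$.
\end{itemize}
\end{defi}

The virtual class does not depend on the chart or on $k$. It is represented, in any neighborhood of $Z$, by the zero set of a sufficiently small regular perturbation of $F^+$; see \cite{Bru,CMS}. By construction it is unchanged if $s$ is deformed through sections with zero set $Z$.

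If $X$ is admissible and $E$ is trivial of rank two, then the set $Z$ of all irreducible flat connections is a piece \cite{FO,LRS1}, and $\lfo(X)=\frac14\deg[Z]^\vir$. If $R(E)$ is itself a piece, the Donaldson invariants of $E$ are the pairings of $[R(E)]^\vir$ with products of $\mu$-classes.

\subsection{Two charts on the same manifold}

Fix $f$, a piece $Z$ and a chart $(M,V,s)$ for it, and let $Z'=f^*Z$. We will construct a chart for $Z'$ with the same underlying manifold $M$.

We take $k=6$ on $X$ and $k=3$ on $X'$. Since $L^2_{j+3}\subset C^j$, pull-back by $f$ is a smooth map on connections and on gauge transformations. Note also that $f^*$ is injective on continuous forms. Indeed the regular values of $f$ are dense, and all of them are attained because $f$ has degree one.

\begin{lemma}\label{lem:embed}
After shrinking $M$, pull-back is an embedding $M\to\B^*(E')$. For $z\in Z$, the image of $T_zM$ contains $H^1_{z'}$.
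\end{lemma}

\begin{proof}
Irreducibility is an open condition, so $f^*A$ is irreducible for $A$ near $Z$. Let $a\in T_zM$ be such that $f^*a$ is exact. Then $f^*(d_za)=0$, so $d_za=0$. Since $f^*$ is injective on $H^1_z$, the form $a$ is exact. Thus pull-back is an immersion along the compact set $Z$, on which it is injective. It is therefore an embedding near $Z$. The last claim holds because $H^1_z\subset T_zM$ and $f^*H^1_z=H^1_{z'}$.
\end{proof}

Identify the tangent space of $\B^*(E')$ at $f^*A$ with $\ker d^*_{f^*A}$. Choose a smooth bundle $\N\to M$ of closed complements to the image of $TM$. The map $(A,\nu)\mapsto[f^*A+\nu]$ identifies a neighborhood of $Z$ in $\N$ with a neighborhood of $Z'$ in $\B^*(E')$.

The kernel of $d^+_{z'}$ on the tangent space at $z'$ is $H^1_{z'}$. By Lemma~\ref{lem:embed}, the Fredholm operator $d^+_{f^*A}\colon\N_A\to\E'_{f^*A}$ is injective for $A\in Z$, hence for all $A$ after shrinking $M$. Choose a smooth bundle $V'\to M$ of complements to its image, and let $\pr_A$ be the projection onto $V'_A$ along that image. The index $\delta$ is the same for $X$ and $X'$, so
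\begin{equation}\label{eq:rank}
\rk V'=\dim M-\delta=\rk V.
\end{equation}
For $A\in M$, and for a 2-form $\beta$ on $X$ of class $L^2_5$ with $\beta^+\in V_A$, set
\[
\varphi_A(\beta)=\beta^+\in V_A,\qquad \varphi'_A(\beta)=\pr_A\big((f^*\beta)^+\big)\in V'_A.
\]
Thus $s(A)=\varphi_A(F_A)$. From now on, $\norm\beta$ is the $L^2_5$ norm.

\begin{prop}\label{prop:chart}
There is a chart for $Z'$ that is isomorphic to $(M,V',s')$, by an isomorphism that restricts to $f^*$ on $Z$, where
\begin{equation}\label{eq:sprime}
s'(A)=\varphi'_A(F_A)+O(\norm{F_A}^2).
\end{equation}
Its exact sequence at $z\in Z$ is
\begin{equation}\label{eq:seqprime}
0\to H^1_{z'}\xrightarrow{\,(f^*)^{-1}\,}T_zM\xrightarrow{\,\varphi'_z\circ d_z\,}V'_z\to\Hh^+_{z'}\to0,
\end{equation}
where the last map is harmonic projection.
\end{prop}

\begin{proof}
Extend $V'$ to a neighborhood of $Z'$ by taking the subspace $V'_A$ at the point $f^*A+\nu$. This subbundle satisfies the condition of Definition~\ref{def:chart}. The corresponding chart is the set of pairs $(A,\nu)$ such that
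\[
(f^*F_A)^++d^+_{f^*A}\nu+(\nu\wedge\nu)^+\in V'_A.
\]
The operator $d^+_{f^*A}$ is an isomorphism from $\N_A$ onto $\ker\pr_A$. By the implicit function theorem, the chart is the graph of a smooth section $A\mapsto\nu(A)$, and $\norm{\nu(A)}_{L^2_3}\leq C\norm{F_A}$. Applying $\pr_A$ to the displayed expression gives \eqref{eq:sprime}.

Differentiating \eqref{eq:sprime} at $z$ gives the middle map of \eqref{eq:seqprime}. The bound on $\nu$ shows that its derivative vanishes on $H^1_z$, which gives the first map.
\end{proof}

\subsection{Comparison of the charts}

The sections $s$ and $s'$ are, to first order, two projections of the curvature. The curvature satisfies two constraints, namely the Bianchi identity and \eqref{eq:isotropic}. We will show that they are enough to make the two projections homotopic.

For $A\in M$, define
\[
C_A=\{\beta\mid d_A\beta=0,\ \beta^+\in V_A\},\qquad \Gamma_A=\{\beta\in C_A\mid q(\beta,\beta)\geq0\}.
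\]
The two constraints imply that $F_A\in\Gamma_A$.

For $z\in Z$, let $P_z\subset C_z$ be the subspace of forms whose harmonic part is self-dual. Then $P_z\subset\Gamma_z$. Every self-dual form can be written as $h+d_z^+a$, where $h\in\Hh^+_z$ and $d_za$ are uniquely determined. Hence $\varphi_z\colon P_z\to V_z$ is an isomorphism, and $C_z=P_z\oplus\Hh^-_z$. Since \eqref{eq:seq} is exact, we also get an exact sequence
\begin{equation}\label{eq:seqP}
0\to H^1_z\to T_zM\xrightarrow{\ d_z\ }P_z\to\Hh^+_z\to0.
\end{equation}
In particular $C_z$ is finite dimensional, and the maximal dimension of a negative definite subspace of $(C_z,q)$ is $m=\dim\Hh^-_z$.

\begin{lemma}\label{lem:kernels}
For $z\in Z$, the kernels of $\varphi_z$ and $\varphi'_z$ in $C_z$ are both negative definite of dimension $m$.
\end{lemma}

\begin{proof}
The first kernel is $\Hh^-_z$. Let $\beta$ lie in the second, so that $(f^*\beta)^+=d^+_{z'}\nu$ for some $\nu\in\N_z$. The form $\gamma=f^*\beta-d_{z'}\nu$ is closed and anti-self-dual, and
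\[
q(\beta,\beta)=q(\gamma,\gamma)=-\norm\gamma^2_{L^2}.
\]
Suppose that $\gamma=0$. Then $f^*\beta$ is exact, so $\beta=d_za$, and $a\in T_zM$ because $\beta^+\in V_z$. The form $\nu-f^*a$ is closed, so by Lemma~\ref{lem:embed} $\nu$ is tangent to the image of $M$. Hence $\nu=0$, so $f^*\beta=0$ and $\beta=0$.

The kernel is therefore negative definite, and its dimension is at most $m$. By \eqref{eq:rank}, its dimension is at least $\dim C_z-\rk V'=m$.
\end{proof}

\begin{lemma}\label{lem:pairing}
Let $C$ be a finite dimensional real vector space with a symmetric form $q$. Let $\varphi\colon C\to V$ and $\varphi'\colon C\to V'$ be linear maps whose kernels are negative definite of the maximal possible dimension. Then there is a bilinear form $B$ on $V\times V'$ such that $B(\varphi c,\varphi'c)>0$ whenever $c\neq0$ and $q(c,c)\geq0$.
\end{lemma}

\begin{proof}
Let $D$ be the radical of $q$, and $H=C/D$. The two kernels map isomorphically onto maximal negative subspaces of $H$. Such subspaces are the points of the Riemannian symmetric space of $O(H)$. Let $H^-$ be the midpoint of the geodesic joining our two points, and $H^+$ its orthogonal complement. The geodesic symmetry at $H^-$ exchanges the two points, and is induced by the map $(x,y)\mapsto(-x,y)$ of $H^+\oplus H^-$. The two subspaces are therefore the graphs of $T$ and $-T$, for some $T\colon H^-\to H^+$ of norm less than $1$.

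Choose a splitting $C=D\oplus H^+\oplus H^-$. The kernels have the form $\{(Sy,Ty,y)\}$ and $\{(S'y,-Ty,y)\}$. After changing the lift of $H^-$ by $(S+S')/2$, we have $S'=-S$. The images of $\varphi$ and $\varphi'$ are then identified with $D\oplus H^+$, in such a way that
\[
\varphi(u,x,y)=(u-Sy,\ x-Ty),\qquad\varphi'(u,x,y)=(u+Sy,\ x+Ty).
\]
Let $B$ be the sum of $q|_{H^+}$ and $\epsilon$ times an inner product on $D$, extended arbitrarily to $V\times V'$. For $c=(u,x,y)$,
\[
B(\varphi c,\varphi'c)=\epsilon|u|^2-\epsilon|Sy|^2+|x|^2-|Ty|^2.
\]
If $q(c,c)\geq0$ then $|y|\leq|x|$. The expression is then at least $\epsilon|u|^2+(1-\norm T^2-\epsilon\norm S^2)|x|^2$, which is positive if $c\ne0$ and $\epsilon$ is small enough.
\end{proof}

The spaces $C_A$ do not form a bundle, as their dimension jumps. The next lemma replaces continuity.

\begin{lemma}\label{lem:compact}
Let $A_j\to z\in Z$ in $M$, and let $\beta_j\in\Gamma_{A_j}$ have norm one. In a slice at $z$, a subsequence of $\beta_j$ converges in $L^2_5$ to a nonzero element of $\Gamma_z$.
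\end{lemma}

\begin{proof}
Write $A_j=z+a_j$, with $a_j\to0$ in $L^2_6$. Since $V$ has finite rank, we may assume that $\beta_j^+$ converges in $L^2_5$. By Rellich's theorem, we may also assume that $\beta_j^-$ converges in $L^2$. The forms
\[
d_z\beta_j^-=-d_z\beta_j^+-[a_j\wedge\beta_j]
\]
converge in $L^2_4$. The operator $d_z$ has injective symbol on anti-self-dual forms, so the elliptic estimate shows that $\beta_j^-$ converges in $L^2_5$. The conditions defining $\Gamma_{A_j}$ pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:uptosign}]
For each $z\in Z$, Lemmas~\ref{lem:kernels} and \ref{lem:pairing} provide a bilinear form $B$ on $V_z\times V'_z$. Extend it smoothly to a neighborhood of $z$ in $M$. By Lemma~\ref{lem:compact}, on a smaller neighborhood there is a constant $c>0$ such that
\begin{equation}\label{eq:positive}
B_A\big(\varphi_A\beta,\varphi'_A\beta\big)\geq c\norm\beta^2\qquad\text{for all }\beta\in\Gamma_A.
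\end{equation}
This condition is convex in $B$, and $Z$ is compact. A partition of unity therefore gives a pairing $B$ that satisfies \eqref{eq:positive} on a neighborhood of $Z$. Choose a metric on $V$, and define $\Theta\colon V'\to V$ by $\langle v,\Theta v'\rangle=B(v,v')$.

Let $z\in Z$. Since $P_z\subset\Gamma_z$, the endomorphism
\[
\Theta_z\circ\varphi'_z\circ(\varphi_z|_{P_z})^{-1}
\]
of $V_z$ has positive definite symmetric part. It therefore has positive determinant. By \eqref{eq:rank}, $\Theta$ is an isomorphism near $Z$, and $\varphi'_z\colon P_z\to V'_z$ is an isomorphism too. Furthermore $\Theta_z$ induces the same map on orientations as $\varphi_z\circ(\varphi'_z|_{P_z})^{-1}$.

Apply \eqref{eq:positive} to $\beta=F_A$, and use \eqref{eq:sprime}. We find
\[
\langle s(A),\Theta s'(A)\rangle\geq c\norm{F_A}^2-C\norm{F_A}^3,
\]
which is positive for $A\notin Z$ close enough to $Z$. Hence the sections $(1-t)s+t\,\Theta s'$ all have zero set $Z$. The two charts thus define the same class, provided that their orientations are matched by $\Theta$.

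It remains to compare these orientations. The map $\varphi_z$ identifies the sequence \eqref{eq:seqP} with \eqref{eq:seq}. The map $\varphi'_z$ identifies \eqref{eq:seqP} with \eqref{eq:seqprime}, acting by $f^*$ on $H^1_z$, and by $f^*$ followed by orthogonal projection on $\Hh^+_z$. So $\Theta$ induces exactly the isomorphism $f_\sharp$ on orientation lines, and the two orientations differ at $z$ by $\sigma_f(z)$. Since $\Theta$ and both orientations are continuous, $\sigma_f$ is locally constant on $Z$. The theorem follows.
\end{proof}

\section{Signs from surgery}\label{sec:signs}

\subsection{General framework}

Write $\pi=\pi_1(X)$. Let $\LL^q(\zz)$ and $\LL(\rr)$ be the 4-periodic quadratic $L$-theory spectra of $\zz$ and $\rr$. We will use only the following three properties of $\pi$.
\begin{itemize}
\item[(A1)] $K_1(\rr\pi)$ is generated by $\rr^\times$ and $\pi$.
\item[(A2)] The assembly map $H_5(B\pi;\LL^q(\zz))\to L^h_5(\zz\pi)$ is surjective.
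\item[(A3)] The component $\kappa_2\colon H_2(\pi;\zz/2)\to L_4^h(\zz\pi)$ of the assembly map is injective.
\end{itemize}
They hold if $\pi$ is torsion-free and satisfies the Farrell--Jones conjecture. Indeed, the $K$-theory assembly maps are then isomorphisms for the regular rings $\zz$ and $\rr$. This gives (A1), and shows that the decoration of $L_*(\zz\pi)$ is irrelevant. The $L$-theory assembly map is an isomorphism as well \cite{LR}, and $H_2(\pi;\zz/2)$ is a 2-local direct summand of its source in degree four \cite{TW}.

The plan is as follows. By (A3), $f$ is normally bordant to a simple self-equivalence of $X$, whose sign function is constant. The change of sign along the bordism is a spinor norm of its surgery obstruction. By (A1), this spinor norm factors through $L_5^h(\rr\pi)$, where by (A2) the obstruction is divisible by two.

We now define the spinor norm in question. For $R=\zz\pi$ or $\rr\pi$, let $U_r(R)$ be the group of automorphisms of the hyperbolic quadratic form with basis $a_1,a_1^*,\dots,a_r,a_r^*$. A representation $\rho\colon\pi\to SO(n)$ sends $U\in U_r(R)$ to an element $U_\rho\in O(nr,nr)$. Let
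\[
\detp\colon O(nr,nr)\to\{\pm1\}
\]
be the homomorphism given by the action on $\ori^+$. The holonomy of a flat connection $z$ on $\g_E$ is a representation $\rho_z\colon\pi\to SO(n)$, because $PU(N)$ is connected.

\subsection{Signs along a normal bordism}

We first recall how orientations behave under stabilization. Let $S$ be the connected sum of $r$ copies of $S^2\times S^2$, with its standard classes $a_i,a_i^*$. Let $L=X\#S$, and let $c\colon L\to X$ be the collapse map. For a flat connection $z$, the map $c^*$ is an isomorphism on $H^0_z$ and $H^1_z$, and there is an orthogonal splitting
\[
H^2_{c^*z}=c^*H^2_z\oplus\big(H^2(S;\rr)\otimes\rr^n\big).
\]
Here $\rr^n$ is the fiber of the oriented bundle $\g_E$ at the point where the sum is made. The subspaces $(a_i+a_i^*)\otimes\rr^n$ span an oriented maximal positive subspace of the second summand. We thus obtain an isomorphism $c_\sharp\colon o_z\to o_{c^*z}$.

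\begin{lemma}\label{lem:stab}
We have $c_\sharp\oo_X=\epsilon\,\eta(z)\,\oo_L$. The sign $\epsilon$ does not depend on $z$, and the sign $\eta(z)$ depends only on $r$, $n$ and the dimensions of $H^0_z$, $H^1_z$ and $\Hh^+_z$.
\end{lemma}

\begin{proof}
This is the usual excision property of the determinant line. Let $z_0$ and $z_1$ be flat. After gauge transformations, both are the product connection in a fixed trivialization over the ball used for the connected sum. So is every connection $A_t$ on the segment joining them.

Give $L$ a metric with a sufficiently thin neck. Linear gluing \cite[Sec.~7.1--7.2]{DK}, \cite[Sec.~3]{Don} provides isomorphisms
\[
\det D_{c^*A_t}\cong\det D_{A_t}\otimes\det\big(H^+(S)\otimes\rr^n\big)^*,
\]
which are continuous in $t$. Hence they relate $\oo_L$ to $\oo_X$ by the same sign at $t=0$ and at $t=1$.

At these two ends, the isomorphism is obtained by extending parallel sections, and by cutting off the harmonic 1-forms and 2-forms of the two summands and projecting them to harmonic forms on $L$. As the neck shrinks, these maps converge to the cohomological maps used to define $c_\sharp$. The sign $\eta$ accounts for reordering the factors of the determinant lines.
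\end{proof}

\begin{prop}\label{prop:bordism}
Let $F\colon W\to X\times[0,1]$ be a smooth degree one normal bordism between homotopy equivalences $f_0\colon X_0\to X$ and $f_1\colon X_1\to X$. Its surgery obstruction in $L^h_5(\zz\pi)$ is represented by a matrix $U\in U_r(\zz\pi)$ such that the function
\[
z\longmapsto\sigma_{f_0}(z)\,\sigma_{f_1}(z)\,\detp(U_{\rho_z})
\]
is constant on $R(E)$.
\end{prop}

\begin{proof}
After surgery in the interior, we may assume that $W$ is connected and that $F$ is an isomorphism on $\pi_1$. Both inclusions $X_i\to W$ are then isomorphisms on $\pi_1$. By handle trading, $W$ is built from $X_0$ with 2-handles and 3-handles only. There are equally many of each, say $r$, because $\chi(X_0)=\chi(X_1)$. Let $L$ be the middle level, and $g\colon L\to X$ the map induced by $F$.

The 2-handles are attached along null-homotopic circles. Since $f_0$ is onto on $\pi_2$, we can choose the null-homotopies so that they close up the cores to spheres that are null-homotopic in $X$. These spheres have trivial normal bundles, because $F$ is a normal map. This gives a decomposition $L=X_0\#S$, whose collapse map $c_0$ satisfies $g\simeq f_0\circ c_0$. Turning $W$ upside down gives a second decomposition $L=X_1\#S$, with $g\simeq f_1\circ c_1$.

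Each of the two copies of $S$ provides a hyperbolic basis of the same module
\[
K=\ker\big(g_*\colon H_2(L;\zz\pi)\to H_2(X;\zz\pi)\big).
\]
The first basis contains the belt spheres of the 2-handles, and the second contains the attaching spheres of the 3-handles. The matrix $U$ relating the two bases represents the surgery obstruction, by its definition in \cite[Ch.~6]{Wal}.

Now let $z\in R(E)$. We have an orthogonal splitting $H^2_{g^*z}=g^*H^2_z\oplus K_z$, where Poincar\'e duality identifies $K_z$ with $K\otimes_{\rho_z}\rr^n$. For $i=0,1$, the isomorphism
\[
(c_i)_\sharp\circ(f_i)_\sharp\colon o_z\to o_{g^*z}
\]
is given by $g^*$, together with the element of $\ori^+(K_z)$ determined by the $i$-th basis. These two isomorphisms therefore differ by $\detp(U_{\rho_z})$.

On the other hand, by Lemma~\ref{lem:stab} they send $\oo_X$ to $\epsilon_i\,\eta(z)\,\sigma_{f_i}(z)\,\oo_L$. The signs $\epsilon_i$ do not depend on $z$. The sign $\eta(z)$ is the same for $i=0$ and $i=1$, since $f_0$ and $f_1$ are homotopy equivalences. Hence $\sigma_{f_0}(z)\sigma_{f_1}(z)\detp(U_{\rho_z})=\epsilon_0\epsilon_1$.
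\end{proof}

\subsection{Spinor norms and assembly}

Let $\rho\colon\pi\to SO(n)$ be a representation, and let $\mathbf 1$ be the trivial representation of the same dimension. For $U\in U_r(\rr\pi)$, set
\[
\chi_\rho(U)=\detp(U_\rho)\,\detp(U_{\mathbf 1}).
\]

\begin{lemma}\label{lem:spinor}
If \textup{(A1)} holds, then $\chi_\rho$ induces a homomorphism $L_5^h(\rr\pi)\to\{\pm1\}$.
\end{lemma}

\begin{proof}
The map $\chi_\rho$ is a homomorphism, and is compatible with stabilization in $r$. The group $L^h_5$ is the quotient of the stable unitary group by the subgroup generated by two kinds of elements \cite[Ch.~6 and 17D]{Wal}. These are the flip exchanging $a_1$ and $a_1^*$, and the automorphisms preserving the span of the $a_i$.

The flip fixes the maximal positive subspace spanned by the $(a_i+a_i^*)\otimes\rr^n$ pointwise, so $\chi_\rho$ is trivial on it.

Let $U$ preserve the span of the $a_i$, and act on it by $u\in GL_r(\rr\pi)$. The span of the $a_i\otimes\rr^n$ is maximal isotropic, so it projects isomorphically onto every maximal positive subspace. It follows that $\detp(U_\rho)$ is the sign of $\det u_\rho$. By (A1), the class of $u$ in $K_1(\rr\pi)$ is that of $\lambda\gamma$, for some $\lambda\in\rr^\times$ and $\gamma\in\pi$. Then $\det u_\rho=\lambda^n=\det u_{\mathbf 1}$, and $\chi_\rho(U)=1$.
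\end{proof}

\begin{lemma}\label{lem:divisible}
If \textup{(A2)} holds, then the image of $L^h_5(\zz\pi)\to L_5^h(\rr\pi)$ consists of multiples of $8$.
\end{lemma}

\begin{proof}
Assembly is natural in the coefficient ring. By (A2), it is enough to show that the map of spectra $j\colon\LL^q(\zz)\to\LL(\rr)$ is $8$ times another map.

Hebestreit, Land and Nikolaus \cite[Theorem~A]{HLN} construct a ring map from $\LL(\rr)$ to the symmetric $L$-spectrum of $\zz$, which splits the map in the other direction. This makes $j$ a map of $\LL(\rr)$-modules. They also prove that there is an equivalence of $\LL(\rr)$-modules
\[
\LL^q(\zz)\simeq\LL(\rr)\oplus\Sigma^{-2}\big(\LL(\rr)/2\big).
\]
On the first summand, $j$ is determined by its effect on $\pi_0$. This is multiplication by $\pm8$, the signature of $E_8$. On the second summand $j$ is null, because $L_{-1}(\rr)=L_{-2}(\rr)=0$.
\end{proof}

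\subsection{Pinch maps}

The \emph{pinch map} associated with $\alpha\in\pi_2(X)$ is the self-equivalence
\[
\psi_\alpha\colon X\longrightarrow X\vee S^4\xrightarrow{\ \mathrm{id}\vee\eta^2\ }X\vee S^2\xrightarrow{\ \mathrm{id}\vee\alpha\ }X,
\]
where $\eta^2$ generates $\pi_4(S^2)$. We choose a smooth representative that is the identity outside a ball $D$.

The following lemma is known to experts; compare \cite{Dav,Kha,Ham}. We include the argument in order to have it in the smooth category, with no spin assumption.

\begin{lemma}\label{lem:normal}
If \textup{(A3)} holds, then every homotopy equivalence $f\colon X'\to X$ is smoothly normally bordant to a pinch map.
\end{lemma}

\begin{proof}
The 5-type of $G/TOP$ is $K(\zz/2,2)\times K(\zz,4)$. A topological normal invariant is thus a pair $(\mathfrak k,\ell)\in H^2(X;\zz/2)\times H^4(X;\zz)$. The class $\ell$ is one eighth of the difference of the signatures, and the Kirby--Siebenmann class is $\mathfrak k^2+\ell$ modulo 2; see \cite{KT}. For $f$ we have $\ell=0$, and since both manifolds are smooth, $\mathfrak k^2=0$.

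Let $x\in H_2(X;\zz/2)$ be Poincar\'e dual to $\mathfrak k$. The surgery obstruction of $f$ vanishes. It is also equal to $\kappa_2$ of the image of $x$ in $H_2(\pi;\zz/2)$ \cite[Prop.~3.6]{Dav}. By (A3) this image is zero, so Hopf's exact sequence shows that $x$ is represented by some $\alpha\in\pi_2(X)$. By Wu's formula, $\langle w_2(X),\alpha\rangle=\langle\mathfrak k^2,[X]\rangle=0$. For such a class $\alpha$, the normal invariant of $\psi_\alpha$ is $(\mathfrak k,0)$ \cite{CH}, \cite[Theorems~18 and 19]{KT}.

Finally, the map $[X,G/O]\to[X,G/TOP]$ is injective. Its kernel is the cokernel of $[\Sigma X,G/TOP]\to H^3(X;\zz/2)$. The image of the latter map contains the reductions of all integral classes, and by Poincar\'e duality these are all of $H^3(X;\zz/2)$. So $f$ and $\psi_\alpha$ have the same smooth normal invariant.
\end{proof}

\begin{lemma}\label{lem:pinch}
For a pinch map $\psi=\psi_\alpha$, the function $\sigma_\psi$ is constant.
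\end{lemma}

\begin{proof}
The bundles $\psi^*E$ and $E$ agree outside $D$. The obstruction to extending this identification is the bundle $(\alpha\circ\eta^2)^*E$ over $S^4$. It is trivial, since it is pulled back from $S^2$ and so has $c_2=0$. Fix an extension. It identifies the two spaces of connections, and it identifies their orientations up to one overall sign.

For a flat connection $z$, the connections $\psi^*z$ and $z$ now agree outside $D$. As $D$ is simply connected and has connected boundary, they differ by an element of $\G(E)$ equal to the identity outside $D$. The resulting automorphism of $H^i_z$ is the identity for $i\leq2$, because restriction to $X\setminus D$ is injective in these degrees. Since $\G(E)$ preserves $\oo_X$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:signs}]
By Lemma~\ref{lem:normal}, there is a normal bordism from a pinch map $\psi$ to $f$. Let $U$ be the matrix given by Proposition~\ref{prop:bordism}. By Lemma~\ref{lem:pinch}, the function $\sigma_f(z)\detp(U_{\rho_z})$ is constant.

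By Lemma~\ref{lem:divisible}, the class of $U$ in $L_5^h(\rr\pi)$ is divisible by two. Lemma~\ref{lem:spinor} then gives $\chi_{\rho_z}(U)=1$ for every $z$. In other words $\detp(U_{\rho_z})=\detp(U_{\mathbf 1})$, which does not depend on $z$. Hence $\sigma_f$ is constant.

If $E$ is trivial and $f$ preserves the homology orientations, then $\sigma_f=1$ at the product connection, by our choice of $\oo_X$ and $\oo_{X'}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Admissibility depends only on the homotopy type, so part (1) follows from Theorems~\ref{th:uptosign} and \ref{th:signs}. So does part (2), since the homeomorphism $f^*$ is compatible with the universal adjoint bundles, and hence with the $\mu$-classes.
\end{proof}

\subsection{Examples and consequences}

We first show that the signs are not constant in general.

\begin{proof}[Proof of Proposition~\ref{prop:lens}]
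Let $J_1$ be the $(2,7)$-torus knot and $J_2$ the knot $5_2$. Choose their chiralities so that their double branched covers are $L(7,1)$ and $L(7,2)$. Let $\tau_i$ be the covering involutions, and $X_i$ their mapping tori. Each $\tau_i$ acts by $-1$ on the fundamental group. So $X_i$ is admissible, and $\pi_1(X_i)=\zz/7\rtimes\zz$.

Since $2\equiv3^2$ modulo $7$, there is an orientation preserving homotopy equivalence $h\colon L(7,1)\to L(7,2)$. The maps $h\circ\tau_1$ and $\tau_2\circ h$ have the same degree and induce the same homomorphism on $\pi_1$. By Olum's theorem \cite{Olu} they are homotopic, so $h$ extends to a homotopy equivalence $X_1\to X_2$.

For the mapping torus of the double branched cover of a knot $J\subset S^3$, Lin, Ruberman and Saveliev proved that $\lfo$ is one eighth of the signature of $J$ \cite[Theorems~B and D]{LRS2}. The signatures of $J_1$ and $J_2$ are $\pm6$ and $\pm2$.
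\end{proof}

Each of these two manifolds has three irreducible flat connections, all binary dihedral. By Theorem~\ref{th:uptosign}, the difference between the two invariants is due entirely to the signs with which they are counted.

Next, Corollary~\ref{cor:main} extends known computations to entire homotopy types.
\begin{itemize}
\item Let $Y$ be an aspherical integral homology sphere. Then $\lfo(S^1\times Y)$ is the Casson invariant of $Y$ \cite{RS1}. The same value is taken by every smooth manifold homotopy equivalent to $S^1\times Y$, with the corresponding orientations.
\item For a smooth homotopy 4-torus, the degree zero invariants of \cite{RS3} agree up to sign with those of $T^4$. The result of \cite{RS3} gives this modulo 2.
\end{itemize}

Finally, we obtain a statement on the maps induced by cobordisms on instanton Floer homology. Let $W$ be a homology cobordism from an integral homology sphere $Y$ to itself. Let $\overline W$ be the closed manifold obtained by identifying its two ends, with the homology orientation given by the direction of $W$.

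\begin{cor}
Assume that $\pi_1(\overline W)$ is torsion-free and satisfies the Farrell--Jones conjecture with coefficients. Then the Lefschetz numbers of all the powers of $W_*\colon I_*(Y)\to I_*(Y)$ depend only on the homotopy type of $\overline W$, with its orientation and homology orientation.
\end{cor}

\begin{proof}
The Lefschetz number of $W_*^m$ is twice the Furuta--Ohta invariant of the $m$-fold cyclic cover of $\overline W$ \cite[Sec.~5]{RS1}. The conjecture with coefficients passes to subgroups, so Corollary~\ref{cor:main} applies to this cover.
\end{proof}

\begin{thebibliography}{CMS03}

\bibitem[BFL14]{BFL} A. Bartels, F.~T. Farrell and W. L\"uck. The Farrell--Jones conjecture for cocompact lattices in virtually connected Lie groups. \emph{J. Amer. Math. Soc.} 27 (2014).

\bibitem[BJ17]{BJ} D. Borisov and D. Joyce. Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds. \emph{Geom. Topol.} 21 (2017).

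\bibitem[BL12]{BL} A. Bartels and W. L\"uck. The Borel conjecture for hyperbolic and CAT(0)-groups. \emph{Ann. of Math.} 175 (2012).

\bibitem[BLR08]{BLR} A. Bartels, W. L\"uck and H. Reich. The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups. \emph{Invent. Math.} 172 (2008).

\bibitem[Bru96]{Bru} R. Brussee. The canonical class and the $C^\infty$ properties of K\"ahler surfaces. \emph{New York J. Math.} 2 (1996).

\bibitem[CH90]{CH} T. Cochran and N. Habegger. On the homotopy theory of simply connected four manifolds. \emph{Topology} 29 (1990).

\bibitem[CMS03]{CMS} K. Cieliebak, I. Mundet i Riera and D. Salamon. Equivariant moduli problems, branched manifolds, and the Euler class. \emph{Topology} 42 (2003).

\bibitem[Dav05]{Dav} J.~F. Davis. The Borel/Novikov conjectures and stable diffeomorphisms of 4-manifolds. \emph{Fields Inst. Commun.} 47 (2005).

\bibitem[DK90]{DK} S.~K. Donaldson and P.~B. Kronheimer. \emph{The geometry of four-manifolds}. Oxford University Press, 1990.

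\bibitem[Don87]{Don} S.~K. Donaldson. The orientation of Yang--Mills moduli spaces and 4-manifold topology. \emph{J. Differential Geom.} 26 (1987).

\bibitem[FO93]{FO} M. Furuta and H. Ohta. Differentiable structures on punctured 4-manifolds. \emph{Topology Appl.} 51 (1993).

\bibitem[Ham22]{Ham} I. Hambleton. A stability range for topological 4-manifolds. arXiv:2209.01189.

\bibitem[HLN21]{HLN} F. Hebestreit, M. Land and T. Nikolaus. On the homotopy type of L-spectra of the integers. \emph{J. Topol.} 14 (2021).

\bibitem[HS92]{HS} M. Hilsum and G. Skandalis. Invariance par homotopie de la signature \`a coefficients dans un fibr\'e presque plat. \emph{J. Reine Angew. Math.} 423 (1992).

\bibitem[Kes00]{Kes} N. Keswani. Relative eta-invariants and $C^*$-algebra $K$-theory. \emph{Topology} 39 (2000).

\bibitem[Kha07]{Kha} Q. Khan. On smoothable surgery for 4-manifolds. \emph{Algebr. Geom. Topol.} 7 (2007).

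\bibitem[KT01]{KT} R.~C. Kirby and L.~R. Taylor. A survey of 4-manifolds through the eyes of surgery. In \emph{Surveys on surgery theory, Vol.~2}, Ann. of Math. Stud. 149, 2001.

\bibitem[LR05]{LR} W. L\"uck and H. Reich. The Baum--Connes and the Farrell--Jones conjectures in $K$- and $L$-theory. In \emph{Handbook of $K$-theory}, Springer, 2005.

\bibitem[LRS18]{LRS1} J. Lin, D. Ruberman and N. Saveliev. On the Fr{\o}yshov invariant and monopole Lefschetz number. arXiv:1802.07704.

\bibitem[LRS21]{LRS2} J. Lin, D. Ruberman and N. Saveliev. On the monopole Lefschetz number of finite order diffeomorphisms. \emph{Geom. Topol.} 25 (2021).

\bibitem[Lus72]{Lus} G. Lusztig. Novikov's higher signature and families of elliptic operators. \emph{J. Differential Geom.} 7 (1972).

\bibitem[Ma20]{Ma} L. Ma. Surgery and excision for Furuta--Ohta invariants on homology $S^1\times S^3$. arXiv:2006.04197.

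\bibitem[Olu53]{Olu} P. Olum. Mappings of manifolds and the notion of degree. \emph{Ann. of Math.} 58 (1953).

\bibitem[RS04]{RS2} D. Ruberman and N. Saveliev. Rohlin's invariant and gauge theory II. Mapping tori. \emph{Geom. Topol.} 8 (2004).

\bibitem[RS05a]{RS1} D. Ruberman and N. Saveliev. Casson-type invariants in dimension four. \emph{Fields Inst. Commun.} 47 (2005).

\bibitem[RS05b]{RS3} D. Ruberman and N. Saveliev. Rohlin's invariant and gauge theory III. Homology 4-tori. \emph{Geom. Topol.} 9 (2005).

\bibitem[Tel07]{Tel} A. Teleman. Harmonic sections in sphere bundles, normal neighborhoods of reduction loci, and instanton moduli spaces on definite 4-manifolds. \emph{Geom. Topol.} 11 (2007).

\bibitem[TW79]{TW} L. Taylor and B. Williams. Surgery spaces: formulae and structure. In \emph{Lecture Notes in Math.} 741, Springer, 1979.

\bibitem[Wal99]{Wal} C.~T.~C. Wall. \emph{Surgery on compact manifolds}. Second edition, Amer. Math. Soc., 1999.

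\bibitem[Weg15]{Weg} C. Wegner. The Farrell--Jones conjecture for virtually solvable groups. \emph{J. Topol.} 8 (2015).

\bibitem[Wei88]{Wei} S. Weinberger. Homotopy invariance of $\eta$-invariants. \emph{Proc. Nat. Acad. Sci. U.S.A.} 85 (1988).

\bibitem[Zen09]{Zen} R. Zentner. A vanishing result for a Casson-type instanton invariant. arXiv:0911.2772.

\end{thebibliography}

\end{document}
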